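\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{On the topological entropy of billiards with analytic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a bounded domain of $\R^d$ with real-analytic boundary. We show that the billiard map of $Q$ has finite topological entropy, with no assumption of convexity or on the curvature. The same holds if the boundary is piecewise of Gevrey class and has finite order of contact with lines, and for every piecewise analytic table in the plane. The proof is a local form of Gromov's volume estimate, in which cohomology is replaced by a plurisubharmonic function of exponential size. It also shows that holomorphic correspondences have finite entropy on every compact complex manifold, K\"ahler or not.
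\end{abstract}

\maketitle

\section{Introduction}

A Lipschitz self-map of a compact manifold has finite topological entropy. Billiard maps escape this principle. As soon as the table is not convex, some trajectories graze the boundary, and near them the map is discontinuous and has unbounded derivative. The entropy can indeed be infinite, as it is for Sinai billiards with infinite horizon \cite{Ch91}. It is then a basic problem to decide which bounded tables have finite topological entropy.

\medskip

Finiteness is clear for a smooth oval of positive curvature, whose billiard map is smooth. Polygons have zero entropy \cite{K87}. Upper bounds are known for Sinai billiards with finite horizon \cite{BD20,Ch91}, for the flow of non-degenerate semi-dispersing billiards \cite{BFK98}, and for the stadium \cite{CT22}. For large classes of planar tables, the entropy of the Liouville measure is finite \cite{KS86}, but this gives no control of the other invariant measures. The closest result to ours is due to Weinreich \cite{W23}. For a planar table bounded by a smooth algebraic curve of degree $m$, he bounds the topological entropy by $\log(2m^2-m-3)$. He extends the billiard to a correspondence on a projective surface and applies the inequality of Gromov and Dinh--Sibony \cite{DS08,G03}.

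These results rely either on the sign of the curvature or on a finite algebraic degree. To our knowledge, the problem was open already for a planar table bounded by one arbitrary non-convex analytic curve. In this paper, we solve it for analytic tables in all dimensions.

\medskip

Let $Q\subset\R^d$, $d\ge2$, be a bounded domain whose boundary is a finite union of \emph{walls}, each of which is a compact subset of a smooth embedded hypersurface. A wall is \emph{Gevrey} if this hypersurface is of some Gevrey class, see Section \ref{ss:gevrey}. This includes the analytic case. A wall is \emph{of finite type} if at none of its points does a line have contact of infinite order with the hypersurface.

The phase space consists of the pairs $(y,v)$, where $y$ is a regular point of $\partial Q$ lying on a single wall and $v$ is a unit vector transverse to this wall and pointing into $Q$. The \emph{billiard map} $T$ sends $(y,v)$ to the position and the velocity just after the next reflection, when they form a point of the phase space. Let $\mathcal M$ be the set where all the iterates of $T$ are defined. We denote by $N_T(n,\eps)$ the largest cardinality of a subset of $\mathcal M$ any two points of which have $j$-th iterates at Euclidean distance at least $\eps$ for some $0\le j<n$. The \emph{topological entropy} of $T$ is
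\[
h_t(T):=\lim_{\eps\to0}\limsup_{n\to\infty}\frac1n\log N_T(n,\eps).
\]
This is also the entropy of the shift on the closure of the space of orbits. By the variational principle, it bounds the entropy of every invariant probability measure on $\mathcal M$.

\medskip

Our main result is as follows.

\begin{theorem}\label{t:main}
Let $Q\subset\R^d$ be a bounded domain whose walls are Gevrey and of finite type. There exists a constant $\Lambda$ such that
\[
N_T(n,\eps)\le \eps^{-4d-2}\Lambda^n\quad\mbox{for all } n\ge1 \mbox{ and } 0<\eps\le1.
\]
In particular, $h_t(T)$ is finite.
\end{theorem}

The only property of the billiard that we use is that each collision solves a monic polynomial equation whose coefficients are Gevrey functions of the previous one. Theorem \ref{t:relation} bounds the entropy of every relation of this kind. As in Gromov's argument \cite{G03}, we count separated orbits by means of the volume of a complex analytic set in the space of orbits. Here, there is no compact complex manifold on which to compute this volume. We bound it instead by the Monge--Amp\`ere mass of a single plurisubharmonic (psh) function of the initial condition. This function is built backwards in time, and each step multiplies its norm by a bounded factor. The proof is given in Section \ref{s:proof}.

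\medskip

Suppose that $\partial Q$ is a compact analytic hypersurface. The set of points of a given line where the contact with $\partial Q$ has infinite order is both open and closed in that line. As $Q$ is bounded, this set is empty. Hence, Theorem \ref{t:main} applies.

\begin{corollary}\label{c:analytic}
The billiard map of every bounded domain of $\R^d$ with real-analytic boundary has finite topological entropy.
\end{corollary}

Straight sides are not of finite type. In the plane, a further argument allows us to include them, together with singular points of the boundary. The next statement therefore covers all bounded semi-analytic tables.

\begin{theorem}\label{t:plane}
Let $Q\subset\R^2$ be a bounded domain whose boundary is a finite union of arcs, each parametrized by a non-constant map which is analytic on a neighbourhood of $[0,1]$. There exists a constant $\Lambda$ such that $N_T(n,\eps)\le\eps^{-4}\Lambda^n$ for all $n\ge1$ and $0<\eps\le1$. In particular, $h_t(T)$ is finite.
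\end{theorem}

Theorem \ref{t:plane} is proved in Section \ref{s:further}. There, we also give an application to non-K\"ahler manifolds and show that the Gevrey regularity in Theorem \ref{t:relation} is optimal.

\section{Preliminaries}\label{s:prelim}

The letter $C$ denotes a positive constant, which may change from line to line. For $c\in\C^D$, we set
\[
P_c(t):=t^D+c_1t^{D-1}+\dots+c_D.
\]

\subsection{Gevrey functions}\label{ss:gevrey}
A smooth map $F$ is \emph{Gevrey} if, locally, there exist $C$ and $s>1$ such that $|\partial^\alpha F|\le C^{|\alpha|+1}(|\alpha|!)^s$ for every multi-index $\alpha$. We do not keep track of $s$. Gevrey maps are stable under products and composition, and satisfy the implicit function theorem \cite{Ko79}. There exist Gevrey cut-off functions for every $s>1$.

For $m\ge0$, we consider the strip
\[
S_m:=\{z\in\C^k:\ |\Im z|\le2^{-m}\}.
\]
The following approximation property is classical.

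\begin{lemma}\label{l:approx}
Let $F$ be a compactly supported Gevrey map on $\R^k$. There exist $0<a<1$, a constant $C$, and entire maps $F_m$, $m\ge0$, such that, setting $e_m:=\exp(-2^{am})$, we have
\begin{enumerate}
\item $|F_m|+|DF_m|\le C$ on $S_m$;
\item $|F_{m+1}-F_m|\le Ce_m$ on $S_{m+1}$;
\item $|F-F_m|\le Ce_m$ on $\R^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier transform of $F$ satisfies $|\hat F(\xi)|\le C\exp(-|\xi|^{1/s}/C)$ for some $s>1$. Take $a<1/s$ and set
\[
F_m(z):=(2\pi)^{-k}\int_{|\xi|\le2^m}\hat F(\xi)e^{iz\cdot\xi}\,d\xi.
\]
The estimates follow from $\int_{|\xi|>2^m}|\hat F|\le Ce_m$ and from the bound $|e^{iz\cdot\xi}|\le e$, valid for $z\in S_m$ and $|\xi|\le2^m$.
\end{proof}

We also need the preparation theorem. It is known to hold for Gevrey functions, with a loss in the index $s$, by work of Bronshtein and Chaumat--Chollet, see \cite{CC95,Th15}. We include a short proof of the form that we use.

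\begin{lemma}\label{l:prep}
Let $F(x,t)$ be a real Gevrey function near $0\in\R^k\times\R$ such that $F(0,\cdot)$ vanishes at $0$ to a finite order $D\ge1$. There exists a Gevrey map $c$, defined near $0\in\R^k$ and with values in $\R^D$, such that $F(x,t)$ and $P_{c(x)}(t)$ have the same zeros near $0$.
\end{lemma}

\begin{proof}
We can assume that $F$ is compactly supported. We first show that, for real $x,c,t$ with $\max|c_i|<1$ and $|t|<1$, we have
\begin{equation}\label{e:division}
F(x,t)=E(x,c,t)P_c(t)+R(x,c,t),
\end{equation}
where $E$ and $R$ are Gevrey and $R$ is a polynomial in $t$ of degree less than $D$.

Write $F=\sum_{m\ge0}G_m$, with $G_0:=F_0$ and $G_m:=F_m-F_{m-1}$. We have $|G_m|\le Ce_{m-1}$ on $S_m$. Fix $m$ and a real $c^0$ with $\max|c^0_i|\le1$. The roots of $P_{c^0}$ have modulus at most $2$. By the pigeonhole principle, there is $h\in[2^{-m-2},2^{-m-1}]$ such that the boundary $\Sigma$ of the rectangle $\{|\Re\tau|\le3,\ |\Im\tau|\le h\}$ is at distance at least $2^{-m}/C$ from these roots. Hence, for a suitable $\delta_m=2^{-mD}/C\le2^{-m-3}$, we have $|P_c|\ge\delta_m$ on $\Sigma$ for all complex $c$ with $|c-c^0|<\delta_m$. Cauchy's formula gives $G_m=E_mP_c+R_m$, where
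\[
E_m:=\frac1{2\pi i}\int_\Sigma\frac{G_m(x,\tau)}{P_c(\tau)}\frac{d\tau}{\tau-t},
\qquad
R_m:=\frac1{2\pi i}\int_\Sigma\frac{G_m(x,\tau)}{P_c(\tau)}\,\frac{P_c(\tau)-P_c(t)}{\tau-t}\,d\tau.
\]
Both functions are holomorphic and bounded by $C\delta_m^{-2}e_{m-1}$ on the complex $\delta_m$-neighbourhood of $\R^k\times\{c^0\}\times[-1,1]$.

We glue these decompositions with a partition of unity in $c$, obtained by rescaling a fixed periodic one of Gevrey index $2$ by the factor $\delta_m$. By Cauchy's estimates, the derivatives of order $l$ of the glued functions are bounded by $C^{l+1}(l!)^2\delta_m^{-l-2}e_{m-1}$. Since
\[
\sum_m2^{mD(l+2)}e_{m-1}\le C^{l+1}(l!)^{D/a},
\]
summing over $m$ and taking real parts gives \eqref{e:division}.

Setting $x=0$ and $c=0$ in \eqref{e:division}, we get $R(0,0,\cdot)=0$ and $E(0,0,0)\ne0$. Differentiating with respect to $c_i$, we get
\[
\partial_{c_i}R(0,0,t)=-E(0,0,t)\,t^{D-i}+O(t^D).
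\]
Hence, the Jacobian matrix of the coefficients of $R$ with respect to $c$ is triangular and invertible. The implicit function theorem gives a Gevrey map $c(x)$ with $c(0)=0$ and $R(x,c(x),\cdot)=0$.
\end{proof}

\subsection{Gevrey relations}
Let $\Gamma$ be a compact subset of $\R^k\times\R^k$. A \emph{chain} of length $n$ is a sequence $(x_0,\dots,x_{n-1})$ such that $(x_j,x_{j+1})\in\Gamma$ for all $j<n-1$ and $x_0$ belongs to the first projection of $\Gamma$. Two chains $x,x'$ are \emph{$\eps$-separated} if $|x_j-x'_j|\ge\eps$ for some $j$. We denote by $N_\Gamma(n,\eps)$ the largest number of pairwise $\eps$-separated chains of length $n$, and define the entropy of $\Gamma$ from it as we did for $T$.

\begin{definition}\label{d:relation}
We say that $\Gamma$ is a \emph{Gevrey relation} if every point of $\Gamma$ has a neighbourhood in which, for every $1\le i\le k$, the points $(x,y)\in\Gamma$ satisfy a monic polynomial equation in $y_i$ whose coefficients are Gevrey functions of $x$.
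\end{definition}

Multiplying the equations, we see that a finite union of Gevrey relations is a Gevrey relation.

For $c=(c^1,\dots,c^k)\in(\C^D)^k$, let $\mathcal R(c)$ be the list, with multiplicities, of the $D^k$ points $y\in\C^k$ such that $P_{c^i}(y_i)=0$ for all $i$. If $\Gamma$ is a Gevrey relation, there exist $D$ and a compactly supported Gevrey map $c:\R^k\to(\R^D)^k$ such that
\begin{equation}\label{e:global}
y\in\mathcal R(c(x))\quad\mbox{for all }(x,y)\in\Gamma.
\end{equation}
Indeed, we extend the local coefficients by means of cut-off functions, multiply the equations associated to a finite cover of $\Gamma$, and equalize the degrees with powers of $y_i$.

By the H\"older continuity of the roots of a polynomial \cite[Section 1.3]{RS02}, for $c,c'$ in a given bounded set,
\begin{equation}\label{e:roots}
\mathcal R(c)\mbox{ and }\mathcal R(c')\mbox{ can be matched at distance at most }C|c-c'|^{1/D}.
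\end{equation}

\subsection{Plurisubharmonic functions}
We normalize $dd^c=i\partial\bar\partial$ and refer to \cite[Chapter III]{Dem} for the following two inequalities.

\emph{Lelong's inequality.} Let $Y$ be an analytic subset of pure dimension $k$ of a Euclidean ball of radius $r$ in $\C^N$. If $Y$ contains the centre, then $\int_Y(dd^c|z|^2)^k\ge\kappa_kr^{2k}$, where $\kappa_k>0$ depends only on $k$, and not on $N$.

\emph{The Chern--Levine--Nirenberg inequality.} If $L$ is a compact subset of a ball $B\subset\C^k$, then $\int_L(dd^cu)^k\le C\sup_B|u|^k$ for every bounded psh function $u$ on $B$, where $C$ depends only on $L$ and $B$.

\medskip

Given a continuous psh function $u$ on an open subset of $\C^k$, we define its \emph{trace}
\[
u^\sharp(c):=\sum_{y\in\mathcal R(c)}u(y),
\]
wherever all the terms are defined.

\begin{lemma}\label{l:trace}
The function $u^\sharp$ is continuous and psh. If $c$ and $y$ are holomorphic maps on a complex manifold such that $y\in\mathcal R(c)$ at every point, then $u^\sharp(c)-u(y)$ is psh on this manifold.
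\end{lemma}

\begin{proof}
The function $u^\sharp$ is continuous by \eqref{e:roots}. Outside the discriminant, it is locally a sum of psh functions. Hence, it is psh. The same argument applies when the $k$ polynomials have different degrees.

For the second assertion, write $P_{c^i}(t)=(t-y_i)P'_i(t)$. The coefficients of $P'_i$ are holomorphic. Choosing one of the two factors for every $i$ splits $u^\sharp(c)$ into $2^k$ traces. All of them are psh, and one of them is $u(y)$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Preparatory lemmas}
We fix a Gevrey relation $\Gamma$ and a map $c$ as in \eqref{e:global}. Lemma \ref{l:approx} gives entire maps $c_m$ approximating $c$, an exponent $a$, and the numbers $e_m$. The constants below depend only on these data.

Let $L\subset\C^k$ be the closed $1$-neighbourhood of the first projection of $\Gamma$. We choose an open ball $B'\subset(\C^D)^k$ containing $c(\R^k)$ and all the sets $c_m(S_m)$. We then choose an open ball $B\subset\C^k$ containing $L$ and all the lists $\mathcal R(c')$ with $c'\in B'$.

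Taking a trace degrades a H\"older exponent, and this loss would accumulate under iteration. We use instead a logarithmic modulus of continuity, as Bianchi and Dinh do for transfer operators in \cite{BiD23}. For a function $u$ on a bounded set, define
\[
\|u\|:=\sup|u|+\sup_{z\ne z'}|u(z)-u(z')|\,\lambda(|z-z'|),
\quad\mbox{where }\lambda(t):=\big(\log(e+1/t)\big)^{2/a}.
\]
This norm is dominated by the Lipschitz norm. Given $C_0>0$ and $0<\alpha\le1$, we have
\begin{equation}\label{e:lambda}
\lambda(C_0t^\alpha)\ge\lambda(t)/C
\quad\mbox{ and }\quad
\lambda(C_0e_{m-1})\ge4^m/C
\end{equation}
for all $t>0$ and $m\ge1$. By \eqref{e:roots} and \eqref{e:lambda}, if $u$ is defined on $B$, then $u^\sharp$ is defined on $B'$ and $\|u^\sharp\|\le C\|u\|$.

The function $u^\sharp\circ c_M$ is controlled only on the thin strip $S_M$. The next lemma extends it to $B$ at a cost that does not depend on $M$.

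\begin{lemma}\label{l:extend}
There exists $A\ge1$ with the following property. For every psh function $u$ on $B$ with $\|u\|<\infty$ and every $M\ge0$, there exists a psh function $v$ on $B$ such that
\[
\|v\|\le A\|u\|\quad\mbox{ and }\quad v=u^\sharp\circ c_M\ \mbox{ on }B\cap S_{M+1}.
\]
\end{lemma}

\begin{proof}
We can assume that $\|u\|=1$. For $0\le m\le M$, set $v_m:=u^\sharp\circ c_m$ on $B\cap S_m$. Set also $S_{-1}:=\C^k$ and $v_{-1}:=0$. Each $v_m$ is psh in the interior of its domain. As the maps $c_m$ are uniformly Lipschitz on the strips $S_m$, we have $\|v_m\|\le C$. Lemma \ref{l:approx}(2) and \eqref{e:lambda} give
\[
|v_m-v_{m-1}|\le\eta_m:=C4^{-m}\quad\mbox{on }B\cap S_m,\quad 0\le m\le M.
\]
Consider the convex functions $\ell_m(z):=\eta_m(2^{m+3}|\Im z|-6)$ and set
\[
w_m:=v_m+\sum_{i=m+1}^M\ell_i\quad\mbox{on }B\cap S_m,\quad -1\le m\le M.
\]
The functions $w_m$ are psh. Since $\sum2^i\eta_i<\infty$, they satisfy $\|w_m\|\le C$. From the identity $w_{m-1}-w_m=v_{m-1}-v_m+\ell_m$ we deduce that, on $B\cap S_m$ and for $0\le m\le M$,
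\begin{align}
w_m&<w_{m-1}\quad\mbox{where }|\Im z|>\tfrac78\,2^{-m},\label{e:outer}\\
w_m&>w_{m-1}\quad\mbox{where }|\Im z|\le\tfrac12\,2^{-m}.\label{e:inner}
\end{align}

Define
\[
v(z):=\max\{w_m(z):\ -1\le m\le M,\ z\in S_m\}.
\]
By \eqref{e:outer}, the function $w_m$ plays no role near $\partial S_m$. Hence, $v$ is locally a maximum of psh functions, and is psh. By \eqref{e:inner}, we have $v=w_M=v_M$ on $B\cap S_{M+1}$. We also have $|v|\le C$.

It remains to bound the modulus of continuity. Take $z,z'\in B$ and $m$ such that $v(z)=w_m(z)$. Let $j\le m$ be the largest index such that $z'\in S_j$. Then
\[
v(z)-v(z')\le\big(w_m(z)-w_j(z)\big)+\big(w_j(z)-w_j(z')\big).
\]
The second term is at most $C/\lambda(|z-z'|)$. The first one vanishes if $j=m$. If $j<m$, it is equal to
\[
\sum_{i=j+1}^m(v_i-v_{i-1}-\ell_i)(z)\le7\sum_{i>j}\eta_i\le C2^{-j}.
\]
In this case, we have $|\Im z|\le\frac78\,2^{-m}$ by \eqref{e:outer}, while $|\Im z'|>2^{-j-1}$. Hence, $|z-z'|\ge2^{-j-4}$, and the first term is at most $C|z-z'|$. This completes the proof.
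\end{proof}

We now replace $c$ by its approximations, with a precision that depends on the time that remains. Fix an integer $\nu$ with $2^{a\nu}\ge2D$. Given integers $n\ge1$ and $M_*\ge0$, set
\[
M_j:=M_*+\nu(n-1-j)\quad\mbox{ and }\quad r_j:=2^{-M_j},\qquad 0\le j\le n-1,
\]
and define
\[
Y:=\big\{z\in(\C^k)^n:\ z_{j+1}\in\mathcal R(c_{M_j}(z_j))\mbox{ for }0\le j<n-1\big\}.
\]
This analytic set is defined by $k(n-1)$ equations. The fibres of its projection $\pi(z):=z_0$ have at most $D^{kn}$ points. Hence, $Y$ has pure dimension $k$.

\begin{lemma}\label{l:shadow}
There exists an integer $M_{\min}$, independent of $n$, with the following property. If $M_*\ge M_{\min}$, then for every chain $x$ of length $n$ there exists $z\in Y$ such that $|z_j-x_j|\le r_j/8$ for all $j$.
\end{lemma}

\begin{proof}
For $M_{\min}$ large, we have $e_{M_j}\le r_j/8$. We construct $z_j$ with $|z_j-x_j|\le e_{M_j}$ by induction, starting from $z_0:=x_0$. Given $z_j$, we have $z_j\in S_{M_j}$. Hence, Lemma \ref{l:approx} gives
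\[
|c_{M_j}(z_j)-c(x_j)|\le Ce_{M_j}.
\]
By \eqref{e:global} and \eqref{e:roots}, there exists $z_{j+1}\in\mathcal R(c_{M_j}(z_j))$ such that
\[
|z_{j+1}-x_{j+1}|\le Ce_{M_j}^{1/D}\le e_{M_j}^{1/(2D)}\le e_{M_{j+1}}.
\]
The second inequality holds for $M_{\min}$ large, and the third one by the choice of $\nu$.
\end{proof}

Consider the K\"ahler form and the open subset of $Y$ given by
\[
\Omega:=\sum_{j=0}^{n-1}r_j^{-2}dd^c|z_j|^2,
\qquad
Y^\circ:=\{z\in Y:\ z_0\in B,\ |\Im z_j|<r_j/2\mbox{ for all }j\}.
\]
By the choice of $B'$ and $B$, all the components $z_j$ of a point of $Y^\circ$ belong to $B$.

\begin{lemma}\label{l:volume}
There exists a constant $\Lambda_0$, independent of $n$ and $M_*$, such that
\[
\int_{Y^\circ\cap\pi^{-1}(L)}\Omega^k\le4^{kM_*}\Lambda_0^n.
\]
\end{lemma}

\begin{proof}
We define psh functions $u_{n-1},\dots,u_0$ on $B$ by descending induction. Set $u_{n-1}:=r_{n-1}^{-2}|z|^2$. Given $u_{j+1}$, set $u_j:=r_j^{-2}|z|^2+v$, where $v$ is given by Lemma \ref{l:extend} applied to $u_{j+1}$ with $M=M_j$. We have $\|u_j\|\le Cr_0^{-2}+A\|u_{j+1}\|$. Therefore,
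\begin{equation}\label{e:size}
\|u_0\|\le CnA^nr_0^{-2}\le Cn(4^\nu A)^n4^{M_*}.
\end{equation}
On $Y^\circ$ we have $z_j\in B\cap S_{M_j+1}$ for all $j$, and hence
\[
u_0(z_0)-\sum_{j=0}^{n-1}r_j^{-2}|z_j|^2
=\sum_{j=0}^{n-2}\Big(u_{j+1}^\sharp\big(c_{M_j}(z_j)\big)-u_{j+1}(z_{j+1})\Big).
\]
By Lemma \ref{l:trace}, the right-hand side is psh on the regular part of $Y^\circ$. It follows that $\Omega^k\le(dd^c(u_0\circ\pi))^k$ there.

Since $\pi$ has finite fibres, it is a local biholomorphism outside a nowhere dense analytic subset of $Y$. This subset has no mass for $\Omega^k$. We deduce that
\[
\int_{Y^\circ\cap\pi^{-1}(L)}\Omega^k\le D^{kn}\int_L(dd^cu_0)^k\le CD^{kn}\|u_0\|^k,
\]
where the last step is the Chern--Levine--Nirenberg inequality. We conclude by \eqref{e:size}.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
We first prove the following general statement, and then check that billiards satisfy its assumption.

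\begin{theorem}\label{t:relation}
For every Gevrey relation $\Gamma\subset\R^k\times\R^k$ there exists a constant $\Lambda$ such that $N_\Gamma(n,\eps)\le\eps^{-2k}\Lambda^n$ for all $n\ge1$ and $0<\eps\le1$.
\end{theorem}

\begin{proof}
Let $M_*\ge M_{\min}$ be the smallest integer such that $2^{-M_*}\le\eps$. Then $2^{M_*}\le C/\eps$, and $r_j\le\eps$ for all $j$. Take a family of pairwise $\eps$-separated chains of length $n$. Lemma \ref{l:shadow} associates to each of them a point of $Y$.

We endow $(\C^k)^n$ with the Hermitian norm $(\sum r_j^{-2}|z_j|^2)^{1/2}$, whose K\"ahler form is $\Omega$. If two chains differ by at least $\eps$ at time $j$, the $j$-th components of the associated points differ by at least $3r_j/4$. Hence, the balls of radius $1/4$ centred at these points are pairwise disjoint. On the ball associated to the chain $x$, we have $|z_j-x_j|<3r_j/8$ for all $j$. As $x$ is real, the intersection of this ball with $Y$ is contained in $Y^\circ\cap\pi^{-1}(L)$. By Lelong's inequality, it has mass at least $\kappa_k4^{-2k}$ for $\Omega^k$. Lemma \ref{l:volume} then gives
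\[
N_\Gamma(n,\eps)\le C4^{kM_*}\Lambda_0^n\le C\eps^{-2k}\Lambda_0^n,
\]
and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Set $k:=2d+1$. We write the points of $\R^k$ as $x=(y,v,t)$, where $t$ stands for the time until the next collision. Given two walls $W$ and $W'$, possibly equal, let $\Gamma_{W,W'}$ be the set of pairs $(x,x')$ such that
\[
y\in\overline Q,\quad|v|=1,\quad t,t'\in[0,\operatorname{diam}Q],\quad y'=y+tv\in W,\quad y'+t'v'\in W',
\]
and $v'$ is the mirror image of $v$ in the tangent hyperplane to $W$ at $y'$. This set is compact.

Fix a point $(\bar x,\bar x')$ of $\Gamma_{W,W'}$. Let $\Phi$ and $\Phi'$ be Gevrey defining functions of the two hypersurfaces near $\bar y'$ and $\bar y'+\bar t'\bar v'$, respectively. Near $(\bar x,\bar x')$, the points of $\Gamma_{W,W'}$ satisfy
\[
y'=y+tv\quad\mbox{ and }\quad v'=v-2\,\frac{\langle v,\nabla\Phi(y+tv)\rangle}{|\nabla\Phi(y+tv)|^2}\,\nabla\Phi(y+tv).
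\]
Thus, $y'=y'(x)$ and $v'=v'(x)$ are Gevrey functions of $x$, and their coordinates satisfy monic equations of degree $1$. The last coordinate $t'$ is a zero of the Gevrey function
\[
F(x,\tau):=\Phi'\big(y'(x)+\tau v'(x)\big).
\]
As $W'$ is of finite type, $F(\bar x,\cdot)$ vanishes at $\bar t'$ to finite order. By Lemma \ref{l:prep}, $t'$ also satisfies a monic equation whose coefficients are Gevrey in $x$.

Therefore, the union $\Gamma$ of the sets $\Gamma_{W,W'}$ is a Gevrey relation. Every orbit $(y_j,v_j)$ of $T$ in $\mathcal M$ gives the chain $x_j:=(y_j,v_j,|y_{j+1}-y_j|)$, and separated orbits give separated chains. Hence, $N_T(n,\eps)\le N_\Gamma(n,\eps)$, and we conclude by Theorem \ref{t:relation}.
\end{proof}

\section{Further results and remarks}\label{s:further}

\subsection{Planar tables with straight sides}
A line that almost coincides with a straight side can hit it anywhere. The collision point is then only a meromorphic function of the line, and Theorem \ref{t:relation} does not apply. We deal with this by running the construction of Lemma \ref{l:volume} in both time directions. We also use the fact, observed by B\l ocki \cite{Bl04}, that in dimension two the Monge--Amp\`ere mass is controlled by the Dirichlet energy.

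\begin{proof}[Proof of Theorem \ref{t:plane}]
\emph{Step 1: coordinates.}
Set $\mathbf e_\theta:=(\cos\theta,\sin\theta)$. We represent the oriented line $\{y:\det(\mathbf e_\theta,y)=h\}$ by $(\theta,h)$. The space of oriented lines has the complexification $\mathcal L:=(\C/2\pi\mathbb Z)\times\C$.

Let $\gamma$ be one of the arcs, and suppose first that it is not contained in a line. There is an analytic function $\vartheta$ such that $\gamma'(\tau)$ is parallel to $\mathbf e_{\vartheta(\tau)}$ for all $\tau$, including the zeros of $\gamma'$. We describe a collision at $\gamma(\tau)$ with incoming direction $\mathbf e_\theta$ by $z=(\tau,\theta)\in[0,1]\times[0,2\pi]$. The incoming and outgoing lines are
\[
p(z):=\big(\theta,\det(\mathbf e_\theta,\gamma(\tau))\big)\quad\mbox{ and }\quad q(z):=p(\tau,2\vartheta(\tau)-\theta).
\]
Both maps extend holomorphically to a complex neighbourhood of $[0,1]\times[0,2\pi]$. The components of $\gamma'$ are linearly independent over $\R$, and hence over $\C$. So, $\det(\mathbf e_\theta,\gamma(\tau))$ is non-constant in $\tau$ for every $\theta\in\C$. It follows that $p$ and $q$ have discrete fibres. The point $(y,v)$ of the phase space is a Lipschitz function of $z$.

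Suppose now that $\gamma$ is straight. We fix two opposite direct orthonormal frames whose first axis contains $\gamma$. In one of them, the incoming line of a given collision has coordinates $z=(\theta,h)$ with $0<|\theta|\le\pi/2$. The outgoing line has coordinates $-z$ in the same frame. Hence, the incoming and outgoing lines are given by local biholomorphisms $p,q:\C^2\to\mathcal L$. The collision point has abscissa $-h/\sin\theta$. In particular, $h/\theta$ is bounded, and $(y,v)$ is a Lipschitz function of $(z,[z])\in\C^2\times\P^1$.

We have obtained a finite disjoint union $P$ of open subsets of $\C^2$, a compact set $K\subset P$, and holomorphic maps $p,q:P\to\mathcal L$ with discrete fibres. Every orbit gives a sequence $z_j\in K$ with $q(z_j)=p(z_{j+1})$.

Both projections of the analytic set $\Gamma:=\{(z,z'):q(z)=p(z')\}$ have discrete fibres. Hence, near every point of $\Gamma$, each coordinate of $z'$ is integral over the holomorphic functions of $z$, and vice versa. By compactness, there exist $r>0$ and $D$ such that the following holds for all $b,b'\in K$. The ball $B(b,5r)$ is contained in $P$. On $\Gamma\cap(B(b,3r)\times B(b',3r))$, each coordinate of $z'$ is a root of a monic polynomial of degree $D$ whose coefficients are holomorphic functions of $z\in B(b,5r)$, bounded by a fixed constant. The same is true with the roles of $z$ and $z'$ exchanged.

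Cover $K$ by finitely many balls $B(b,r)$ with $b\in K$. Up to a factor $C^n$, it is enough to count separated orbits such that $z_j\in B(b_j,r)$ for a given sequence $b_0,\dots,b_{n-1}$. Set
\[
G:=\Big\{z\in\prod_{j=0}^{n-1}B(b_j,3r):\ q(z_j)=p(z_{j+1})\mbox{ for all }j<n-1\Big\},
\qquad\Omega:=\sum_{j=0}^{n-1}dd^c|z_j|^2.
\]
The set $G$ is locally defined by $2(n-1)$ equations, and its projection to each factor has fibres with at most $D^{2n}$ points. Hence, it has pure dimension $2$.

\medskip
\emph{Step 2: potentials.}
We claim that, for every $i$, there is a continuous psh function $U_i$ on $B(b_i,5r)$ such that $|U_i|\le C^n$ and $U_i(z_i)-\sum_j|z_j|^2$ is psh on the regular part of $G$.

Let $u$ be a continuous psh function on $B(b',5r)$ with $|u|\le H$. The function
\[
\max\big(u,\ H(|z'-b'|^2/r^2-16)\big)
\]
equals $u$ on $B(b',3r)$ and equals its second argument near $\partial B(b',5r)$. So, it extends to a psh function on $\C^2$. Take its trace over the roots of the polynomials of Step 1. This gives a continuous psh function $u'$ on $B(b,5r)$ with $|u'|\le CH$. By Lemma \ref{l:trace}, $u'(z)-u(z')$ is psh along every holomorphic map to $\Gamma\cap(B(b,3r)\times B(b',3r))$. The same construction works in the opposite direction. We apply it from time $n-1$ down to time $i$, and from time $0$ up to time $i$, adding $|z_j|^2$ at each time $j$. The sum of the two resulting functions has the required properties.

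\medskip
\emph{Step 3: energy.}
For $0<\delta\le1$, set
\[
\psi(z):=|z|^2+\log(|z|^2+\delta^2)\quad\mbox{ and }\quad\Theta:=i\partial\psi\wedge\bar\partial\psi.
\]
The constants below do not depend on $\delta$. Let $\chi$ be a non-negative cut-off function equal to $1$ on $B(b_i,3r)$ and supported in $B(b_i,4r)$. On bounded sets, we have $|\nabla\psi|\le C/|z|$ and $|dd^c\psi|\le C/|z|^2$. Moreover, $dd^c\Theta=-(dd^c\psi)^2$. Hence, $dd^c(\chi\Theta)+\chi(dd^c\psi)^2$ is bounded by $C/|z|^3$, which is locally integrable in $\C^2$. The mass of $\chi(dd^c\psi)^2$ is also bounded, since $dd^c\log(|z|^2+\delta^2)$ is the pull-back of the Fubini--Study form by the embedding $z\mapsto[\delta:z]\in\P^2$. So, $dd^c(\chi\Theta)$ has bounded mass. By Step 2,
\begin{equation}\label{e:energy}
\int_G\Theta(z_i)\wedge\Omega\le D^{2n}\int\chi\Theta\wedge dd^cU_i=D^{2n}\int U_i\,dd^c(\chi\Theta)\le C^n.
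\end{equation}

Set $\Psi:=\sum_j\psi(z_j)$ and $\rho:=\prod_j\chi_j(z_j)$, where $0\le\chi_j\le1$ are translates of a fixed cut-off function, equal to $1$ on $B(b_j,2r)$ and compactly supported in $B(b_j,3r)$. We have
\[
-dd^c\rho\le Cn\,\Omega\quad\mbox{ and }\quad i\partial\Psi\wedge\bar\partial\Psi\le n\sum_j\Theta(z_j).
\]
Stokes' formula on $G$ and \eqref{e:energy} give
\begin{equation}\label{e:plane-volume}
\int_G\rho\,(dd^c\Psi)^2=-\int_Gdd^c\rho\wedge i\partial\Psi\wedge\bar\partial\Psi\le C^n.
\end{equation}

\medskip
\emph{Step 4: counting.}
The form $dd^c\Psi$ is the pull-back of the product K\"ahler form of $(\C^2\times\P^2)^n$ by the embedding $\iota_\delta(z):=(z_j,[\delta:z_j])_j$. At a collision with a straight side, $[\delta:z_j]$ tends to $[0:z_j]$ as $\delta\to0$. By the Lipschitz properties of Step 1, there is a constant $0<\sigma<r$ with the following property. Given a finite family of $\eps$-separated orbits, for $\delta$ small enough the images of any two of them by $\iota_\delta$ are at distance at least $\sigma\eps$ in some factor $\C^2\times\P^2$.

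Around each of these image points, take the product of the standard affine charts centred at its components. On the unit ball of each chart, the Fubini--Study metric is comparable to the Euclidean one. Hence, the Euclidean balls of radius $\eps/C$ in these product charts are pairwise disjoint, and $\rho=1$ on them. By Lelong's inequality applied to $\iota_\delta(G)$, each of them contributes at least $\eps^4/C$ to \eqref{e:plane-volume}. The family thus has at most $\eps^{-4}C^n$ elements.
\end{proof}

\subsection{Correspondences on non-K\"ahler manifolds}
Dinh and Sibony \cite{DS08} bound the entropy of a correspondence on a compact K\"ahler manifold by means of its dynamical degrees. For holomorphic correspondences, finiteness does not require the K\"ahler assumption.

\begin{corollary}
Let $X$ be a compact complex manifold and $\Gamma\subset X\times X$ an analytic set whose first projection has finite fibres. Then the entropy of $\Gamma$ is finite.
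\end{corollary}

\begin{proof}
Take finitely many charts of $X$, with pairwise disjoint images in $\C^k$, and compact subsets of these charts which cover $X$. Reading $\Gamma$ in these compact sets, we obtain a compact set $\Gamma'\subset\C^k\times\C^k$. Every chain of $\Gamma$ lifts to a chain of $\Gamma'$, and $\eps$-separated chains have $\eps/C$-separated lifts.

Locally on $\Gamma'$, each coordinate $y_i$ is a root of a monic polynomial with coefficients holomorphic in $x$. Let $\zeta_1,\dots,\zeta_D$ be its roots. Then $\Re y_i$ and $\Im y_i$ are roots, respectively, of
\[
\prod_{\alpha,\beta}\Big(t-\frac{\zeta_\alpha+\bar\zeta_\beta}{2}\Big)
\quad\mbox{ and }\quad
\prod_{\alpha,\beta}\Big(t-\frac{\zeta_\alpha-\bar\zeta_\beta}{2i}\Big).
\]
The coefficients of these polynomials are real and real-analytic in $x$. Hence, $\Gamma'$ is a Gevrey relation in $\R^{2k}$, and Theorem \ref{t:relation} applies.
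\end{proof}

\subsection{On the assumptions}
Theorem \ref{t:relation} fails in every Denjoy--Carleman class whose defining sequence grows faster than all the Gevrey ones.

\begin{proposition}\label{p:sharp}
Let $(\mu_l)_{l\ge0}$ be positive numbers such that $\log\mu_l/(l\log l)\to\infty$. There exists a smooth function $f$ on $\R$, with $|f^{(l)}|\le\mu_l$ for all $l$, such that the relation
\[
\{(x,y)\in[0,1]^2:\ (y-f(x))(y^2-x)=0\}
\]
has infinite entropy.
\end{proposition}

\begin{proof}
Fix a function $\varphi\ge0$ of Gevrey index $2$, supported in $(0,1)$ and with maximum $1$. For $j\ge2$, take an integer $m=m_j\ge j$ and divide $I_j:=[2^{-j},2^{1-j}]$ into $2^{jm}$ equal intervals. Let $f_j$ be equal, on each of them, to the rescaled copy of $2^{-2^m}\varphi$, and to $0$ outside $I_j$. For $l\ge1$, we have
\[
|f_j^{(l)}|\le C^{l+1}(l!)^2\,2^{-2^m}2^{2jml}\le C^{l+1}(l!)^2(2jl)^{2jl}.
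\]
The last expression does not depend on $m$, and is at most $2^{-j}\mu_l$ for all but finitely many $l$. Taking $m_j$ large, we obtain $|f_j^{(l)}|\le2^{-j}\mu_l$ for all $l\ge0$. Set $f:=\sum_jf_j$.

Applying $f$ once and then $m_j$ square roots maps each of the small intervals of $I_j$ onto $[0,1/2]\supset I_j$. Keeping every other interval, we obtain a horseshoe with $2^{jm_j-1}$ disjoint branches in $m_j+1$ steps. Hence, the entropy is at least $(jm_j-1)\log2/(m_j+1)$, which tends to infinity with $j$.
\end{proof}

Proposition \ref{p:sharp} concerns general relations, and we do not claim that the regularity in Theorem \ref{t:main} is optimal for billiards. Our results also leave open the case of piecewise analytic tables in dimension $d\ge3$ whose walls contain segments. Finally, they concern the billiard map and not the billiard flow, whose entropy can be infinite \cite{Bu06}.

\end{document}
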